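\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\title{A Deterministic Truthful Approximation Scheme\\
for Large Supply Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a \emph{multi-unit combinatorial auction}, $m$ items, each available
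in $B$ copies, are sold to bidders who have arbitrary valuations for
bundles and answer demand queries. When $B$ is large, the optimal
welfare can be approximated to within $1+\eps$, even by a randomized
mechanism that is truthful in expectation. Deterministic truthful
mechanisms have not kept pace. To our knowledge, the best published
ratio for any supply polynomial in $m$ is still the $O(\log m)$ of
Bartal, Gonen and Nisan from 2003.

We give a deterministic truthful mechanism that runs in polynomial time
and attains a ratio of $1+\eps$ whenever $B=\Omega(m^6/\eps^5)$. It
offers item prices to each bidder and assumes nothing about the
valuations. The prices come from a primal-dual process in which every
allocation raises the prices of the items it uses. We show that such a
process can be initialized from the bids themselves without losing
truthfulness, by splicing at most $m+1$ of its executions. As a
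consequence, we obtain a deterministic truthful approximation scheme for
routing unit demands in large capacity networks when the terminals,
values and edge costs are all private. For logarithmic supply, our
approximation scheme is universally truthful but randomized.
\end{abstract}

\section{Introduction}

\noindent{\bf The problem.} We consider the \emph{multi-unit
combinatorial auction problem} with general valuations. There are $n$
bidders and a set $U$ of $m$ items, with $B$ copies of each item. Bidder
$i$ has a valuation $v_i:2^U\to\mathbb{R}_{\ge0}$ with
$v_i(\emptyset)=0$. An allocation gives each bidder a bundle
$X_i\subseteq U$, and it is \emph{feasible} if no item lies in more than
$B$ bundles. The aim is to maximize the \emph{welfare}
$\sum_i v_i(X_i)$, whose optimal value we denote by $\OPT$. Since a
valuation has exponential size, it is accessed through \emph{value
queries} and \emph{demand queries}. The latter specify item prices and
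ask for a most profitable bundle.

\head{The setting.} The whole valuation of a bidder is private. A
mechanism chooses an allocation and payments, and it is \emph{truthful}
if no bidder can increase his value minus his payment by reporting a
different valuation, whatever the others report. We seek deterministic
truthful mechanisms that use polynomial time and polynomially many
queries. A large supply does not make the VCG mechanism usable. Indeed,
adding $B-1$ bidders who place a huge value on $U$, and none on smaller
bundles, recovers the single-copy problem, whose exact solution takes
exponential communication~\cite{NS}.

\head{The motivation.} For \emph{single-minded} bidders, large supply is
known to help deterministic mechanisms. Azar, Gamzu and
Gutner~\cite{AGG} attain a ratio approaching $\frac{e}{e-1}$ for
$B=\Omega(\ln m)$. Their algorithm treats the dual variables as prices,
and raises them after each allocation. Its truthfulness rests on the
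fact that the execution preceding the selection of a request is not
affected by that request.

Their algorithm orders the requests by their bids, which a bidder with
several options can exploit. If the order is fixed instead, then the
same fact yields truthfulness for general valuations~\cite{BGN}.
However, the process is now online, and it suffers the logarithmic loss
of online admission control~\cite{AAP}. To avoid this loss, early prices
must anticipate later bidders. Early purchases then depend on later
bids, so a later bidder's prices cannot simply react to those purchases.
Nor can we ignore them, since many nearly indifferent bidders may all
choose the same item. Randomized mechanisms escape this circle by
sampling or by lotteries. This leaves the question of whether a large
supply allows a \emph{deterministic} truthful mechanism to approach the
optimum for general valuations. We answer it affirmatively, for a supply
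that is polynomial in $m$ and independent of $n$.

\subsection{Our results}

\noindent{\bf A deterministic truthful approximation scheme.} Our main
result is a deterministic truthful polynomial-time mechanism with ratio
$1+\eps$ for $B=\Omega(m^6/\eps^5)$. It holds for arbitrary valuations,
with no bound on their magnitudes. In this range of supply, it improves
the ratio $O(\log m)$ of~\cite{BGN}.

We raise prices after each allocation, as in~\cite{AGG}, but fix the
order and make the price update additive. Two executions that start
from nearby prices may then disagree on the bundles of most winners, yet
they sell almost the same quantities to every block of consecutive
bidders. For each bidder, we compute good starting prices from the other
bids and round them to a grid. The offset of the grid grows with the
bidder's position in the order. As a result, at most $m+1$ starting
vectors are used for all but a few bidders, each on what is essentially
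one block. The allocation is a splice of the corresponding executions.

\head{Routing with private terminals.} The mechanism applies to
unit-demand routing in networks whose edges have capacity $B$, when each
agent has a private list of alternative connections and private edge
costs.

\head{Logarithmic supply.} We do not know whether a deterministic
approximation scheme exists for $B=O(\eps^{-2}\ln m)$, and we have not
optimized the exponents above. For comparison, we show that exponential
prices and a random order give a universally truthful scheme when
$B=\Omega(\eps^{-2}\ln(m/\eps))$. The proof of this secondary result
follows known random-order arguments.

\subsection{Related work}

Bartal, Gonen and Nisan~\cite{BGN} gave a deterministic truthful
mechanism for general valuations with ratio $O(Bm^{1/(B-2)})$, and with
ratio $O(\log m)$ for $B=\Omega(\log m)$. Lavi and Swamy~\cite{LS}
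attained $1+\eps$ for logarithmic supply, with truthfulness in
expectation, and Kesselheim et al.~\cite{KRTV} did so online under
random arrivals. Krysta and V\"ocking~\cite{KV} gave universally
truthful mechanisms for every supply, whose ratio is logarithmic when
the supply is logarithmic. Near-optimal price updates are known for random
arrivals~\cite{AD,GM}, and for stochastic arrivals with one
sample~\cite{GSW}. The single-minded case was studied
in~\cite{APTT,BKV,AGG}. Deterministic approximation schemes for
multi-minded bidders with explicit bids are known for one
good~\cite{DN}, and for a constant number of goods if the supply may be
slightly exceeded~\cite{KTV}. They optimize exactly over a restricted
range of allocations. For constant $B$, mechanisms of that kind need
exponential communication to attain a ratio of
$m^{1-\eps}$~\cite{DSS}.

Several of our tools come from other contexts. Pricing a bidder from the
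other bids is standard~\cite{GHKSW}. Goldberg and Hartline~\cite{GH}
used randomly shifted rounding to make such prices agree, and Aggarwal
et al.~\cite{AFGHIS} derandomized digital goods auctions by a different
method. Hsu et al.~\cite{HMRRV} studied the excess demand caused by
ties. Shifted rounding of vectors, and the choice of a shift that avoids
all grid boundaries, appear in~\cite{SZ,HK}. The inequality behind
Claim~\ref{cl:stable}(a) is the one used to prove stability of
subgradient descent~\cite{BFGT}. Taking many small steps to obtain a
fractional solution is in the spirit of~\cite{GK}. As far as we know,
choosing the shift by position and splicing executions is new.

\section{Preliminaries}

We identify bundles with their characteristic vectors. We write
$\|\cdot\|$ for the Euclidean norm, $\mathbf 1$ for the all-ones vector,
and $(\cdot)_+$ for the coordinatewise positive part. Let
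$h_i=\max_S v_i(S)$, which is the value of a bundle demanded at zero
prices.

\begin{definition}
For prices $q\in\mathbb{R}^U_{\ge0}$, the \emph{demand} $D_i(q)$ is a
bundle $X$ maximizing the utility $v_i(X)-\ip qX$. Ties are broken by an
arbitrary fixed rule, except that $D_i(q)=\emptyset$ if the maximum
utility is $0$.
\end{definition}

Adding the two inequalities that express the optimality of $D_i(q)$ and
$D_i(q')$ gives the \emph{law of demand}:
\begin{equation}\label{eq:law}
\ip{q-q'}{D_i(q)-D_i(q')}\le 0 .
\end{equation}

\begin{definition}
A \emph{pricing rule} computes for every bidder $i$ an \emph{offer}
$q_i\in\mathbb{R}^U_{\ge0}$ from the reports of the other bidders. It
gives him the bundle $X_i=D_i(q_i)$ and charges him $\ip{q_i}{X_i}$.
\end{definition}

\begin{theorem}[folklore]\label{th:truthful}
Every pricing rule is truthful and individually rational, and its
payments are nonnegative.
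\end{theorem}

\begin{proof}
A bidder cannot change his offer. A true report gives him a best bundle
at that offer, and the empty bundle is free.
\end{proof}

The difficulty is therefore to obtain feasibility on every profile
together with high welfare. As usual, a report is a valuation with its
oracles. If queries are answered interactively, truth-telling is an ex
post equilibrium. We do not claim the stronger guarantee for interactive
protocols that is studied in~\cite{DRV,Qiu}.

\section{Multi-unit Combinatorial Auction}\label{sec:main}

\subsection{The algorithm}

Figure~\ref{fig:lp} shows the relaxation of the problem and its dual.
Any prices $y$ become dual feasible when $z_i$ is set to the maximum
utility of bidder $i$. Hence an allocation is nearly optimal if all
bidders receive their demands at prices close to a common vector, and
every item with a substantial price is almost sold out.

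\begin{figure}[ht]
\centering
\fbox{$\displaystyle
\begin{array}{ll@{\qquad\quad}ll}
\max & \sum_{i,S} v_i(S)\,x_{iS} &
\min & B\sum_j y_j+\sum_i z_i\\[1ex]
\text{s.t.} & \sum_{i}\sum_{S\ni j}x_{iS}\le B\quad\forall j &
\text{s.t.} & z_i+\sum_{j\in S}y_j\ge v_i(S)\quad\forall i,S\\[1ex]
& \sum_S x_{iS}\le1\quad\forall i,\qquad x\ge0 & & y,z\ge0
\end{array}$}
\caption{The linear relaxation (left) and its dual (right).}
\label{fig:lp}
\end{figure}

Throughout this section we assume that $1/\eps\ge25$ is an integer, that
$m$ is a perfect square, and that
\begin{equation}\label{eq:supply}
B\ge 2\cdot10^4\, m^6/\eps^5 .
\end{equation}
The parameters of the algorithm are
\begin{gather*}
k=\lfloor\eps B\rfloor,\qquad C=(1-4\eps)B,\qquad H=\frac{mB}{\eps^2},
\qquad J=4mH,\\
\gamma=\frac{\eps^3}{m},\qquad
T=\Big\lceil\frac{\ln(2mH)}{\gamma}\Big\rceil,\qquad
d=\frac{3\sqrt m}{\gamma},\qquad
\delta=\frac{\eps B}{32m^{3/2}} .
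\end{gather*}
We also set $\rho=5md/\delta$. Substitution and \eqref{eq:supply} give
\begin{equation}\label{eq:params}
\gamma H=\eps B,\qquad d\le\eps B,\qquad
2\sqrt{mH}\le\delta\sqrt m=\frac{\eps B}{32m},\qquad
\rho=\frac{480m^4}{\eps^4B}<\frac12 .
\end{equation}

A \emph{market} is a pair $(N,\Lambda)$, where $\Lambda>0$ and $N$ is a
set of bidders with $h_i\le\Lambda$. Its prices are measured in units of
$\beta=\Lambda/H$, so a vector of \emph{levels} $a\ge0$ stands for the
prices $\beta a$. Procedure \textsf{Run} is the basic price-raising
process. We call a run \emph{integral} if $g=1$ and \emph{fractional} if
$g=J$. The \emph{load} of a bidder is the increase in $a$ during his
turn. It lies in $[0,1]^U$, and in an integral run it is his demanded
bundle.

\begin{algorithm}[ht]
\caption{\textsf{Run}$(N,\Lambda,a,g)$}
\begin{algorithmic}[1]
\Require A market $(N,\Lambda)$, starting levels $a\ge0$, and a
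granularity $g\in\{1,J\}$
\Ensure The final levels
\For{$i\in N$, in increasing order of index}
  \State \textbf{repeat} $g$ times: $a\gets a+\frac1g D_i(\beta a)$
\EndFor
\State \textbf{return} $a$
\end{algorithmic}
\end{algorithm}

We need starting levels from which the expensive items sell about $C$
copies. To find them, define
\[
G(a)=(1-\gamma)\big(\textsf{Run}(N,\Lambda,a,J)-C\mathbf 1\big)_+ .
\]
The \emph{base vector} $\pi(N,\Lambda)$ is the result of applying $G$ to
the zero vector $T$ times. For $\theta\in[0,1)$, let $[a]_\theta$ be the
rounded vector with coordinates $\delta\lfloor a_j/\delta+\theta\rfloor$.
If $a\ge0$, then $[a]_\theta\ge0$ and
$\|[a]_\theta-a\|_\infty\le\delta$.

Mechanism \textsf{Spliced-Prices} is the pricing rule whose offers are
computed as follows. Bidders are ranked by decreasing $h_i$, with ties
broken by index.

\begin{algorithm}[ht]
\caption{\textsf{Spliced-Prices}$(\eps)$: the offer to bidder $i$}
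\begin{algorithmic}[1]
\Require The reports of all bidders except $i$
\Ensure The offer $q_i$
\State \textbf{if} fewer than $k$ other bidders have a positive
$h$-value \textbf{then return} $0$ \label{ln:zero}
\State Let $\Lambda'$ be the $k$-th highest $h$-value of the other
bidders, and let $N'$ consist of the other bidders without their $k$
highest ranked ones \label{ln:market}
\State Let $\pi'=\pi(N',\Lambda')$ and
$N'_{<i}=\{i'\in N':i'<i\}$
\State Let
$u'=\|\textsf{Run}(N'_{<i},\Lambda',\pi',J)-\pi'\|_1/(2mB)$
\State Let $\theta_i$ be the least $\theta\ge u'$ such that every
$\pi'_j/\delta+\theta$ is at distance at least $2d/\delta$ from the
integers \label{ln:safe}
\State \textbf{return}
$(\Lambda'/H)\cdot\textsf{Run}(N'_{<i},\Lambda',[\pi']_{\theta_i},1)$
\end{algorithmic}
\end{algorithm}

Informally, $u'$ measures how far the sale has progressed when bidder
$i$ is reached. It determines the offset of the grid, and
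line~\ref{ln:safe} moves the offset slightly, so that the rounding would
be the same had the report of $i$ been included.

\subsection{Analysis}

The goal of this subsection is the following theorem.

\begin{theorem}\label{th:main}
Under the above assumptions, \textsf{Spliced-Prices}$(\eps)$ is a
deterministic truthful mechanism that always returns a feasible
allocation of welfare at least $(1-25\eps)\OPT$. Its running time and
number of queries are polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{corollary}\label{cor:main}
There is a constant $K$ such that, for every $\eps\in(0,1]$, the
multi-unit combinatorial auction problem with general valuations and
$B\ge Km^6/\eps^5$ has a deterministic truthful polynomial-time
$(1+\eps)$-approximation mechanism.
\end{corollary}

The corollary follows by using the parameter $1/\lceil50/\eps\rceil$,
and adding worthless items to make $m$ a square. For a market
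$(N,\Lambda)$ we use the following notation.
\begin{itemize}
\item We write $\pi=\pi(N,\Lambda)$. The \emph{guide} is the fractional
run on $N$ that starts from $\pi$.
\item For $Q\subseteq N$, the vector $L(Q)$ is the total load of $Q$ in
the guide, and $L=L(N)$.
\item A \emph{block} is a set of bidders that are consecutive in $N$.
\end{itemize}

\head{Stability.} The next five claims hold in every market.

\begin{claim}\label{cl:bounded}
In any run, a level that starts at most $H+1$ stays at most $H+1$, and
the total load has $\ell_1$-norm at most $2mH$.
\end{claim}

\begin{proof}
An item whose level is at least $H$ costs at least $\Lambda$. No bundle
containing it has positive utility, so it is not demanded. Levels are
nonnegative and rise by at most $1$ at a time. Thus each item has total
load at most $H+1\le2H$.
\end{proof}

\begin{claim}\label{cl:stable}
Consider two runs on the same market whose starting levels are at
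distance $\Delta$. After each bidder, their levels are at distance
\begin{enumerate}
\item[(a)] at most $\Delta+1$, if both runs are fractional;
\item[(b)] at most $\Delta+2\sqrt{mH}$, if one is integral and the other
fractional.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Suppose that a step begins at levels $a,a'$, with demands $X,X'$. By
\eqref{eq:law},
\[
\Big\|a-a'+\frac{X-X'}{J}\Big\|^2
\le\|a-a'\|^2+\frac{\|X\|_1+\|X'\|_1}{J^2}.
\]
By Claim~\ref{cl:bounded}, the sum of $\|X\|_1/J$ over all steps is at
most $2mH$, and the same holds for $X'$. So the squared distance grows
by at most $4mH/J=1$ in total.

(b) Suppose that a bidder's turn begins at levels $b$ in the integral
run and $a$ in the fractional run. Let $X$ be his demand in the former,
and let $X^1,\dots,X^J$ be his demands in the latter. Put
$x=\frac1J\sum_sX^s$ and $z^s=\frac1J\sum_{r<s}X^r$, so that
$0\le z^s\le x$. Applying \eqref{eq:law} to the levels $b$ and $a+z^s$
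gives
\[
\ip{b-a}{X-X^s}\le\ip{z^s}{X-X^s}\le\ip xX .
\]
Averaging over $s$ yields $\ip{b-a}{X-x}\le\ip xX$. Therefore
\[
\|b+X-a-x\|^2\le\|b-a\|^2+2\ip xX+\|X-x\|^2
=\|b-a\|^2+\|X\|^2+\|x\|^2 .
\]
Both $X$ and $x$ lie in $[0,1]^U$, so the last two terms are at most
$\|X\|_1+\|x\|_1$. By Claim~\ref{cl:bounded}, these sum to at most $4mH$
over all bidders.
\end{proof}

\begin{claim}\label{cl:base}
The base vector has the following properties.
\begin{enumerate}
\item[(a)] $\|\pi-\pi(N\setminus\{i\},\Lambda)\|\le d$ for every
$i\in N$.
\item[(b)] $L_j\le(1-2\eps)B$ for every item $j$, and
$L_j\ge(1-5\eps)B$ if $\pi_j>d$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Let $G'$ be the map $G$ of the market without $i$. Compare a
fractional run on $N$ with one on $N\setminus\{i\}$. By
Claim~\ref{cl:stable}(a), the bidders before $i$ add at most $1$ to the
distance, and so do the bidders after $i$. The load of $i$ adds at most
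$\sqrt m$. Taking positive parts does not increase distances, so
\[
\|G(a)-G'(a')\|\le(1-\gamma)\big(\|a-a'\|+3\sqrt m\big).
\]
Both iterations start from $0$. By induction, their distance never
exceeds $3\sqrt m/\gamma=d$.

(b) Let $a^0=0$ and $a^{t+1}=G(a^t)$, so that $\pi=a^T$. Let
$r_t=\|a^{t+1}-a^t\|$. Claims~\ref{cl:bounded} and~\ref{cl:stable}(a)
give $r_0\le2mH$ and $r_{t+1}\le(1-\gamma)(r_t+1)$. Hence
\[
\|G(\pi)-\pi\|=r_T\le(1-\gamma)^T\cdot2mH+\frac{1-\gamma}{\gamma}
\le\frac1\gamma\le d .
\]
By Claim~\ref{cl:bounded} and induction, all coordinates of $\pi$, and
thus of $\pi+L$, are at most $H+1$. Fix $j$, and let
$f=\pi_j+L_j-C\le H$. Then $G(\pi)_j=(1-\gamma)f_+$. From
$(1-\gamma)f\le\pi_j+d$ we get $f\le\pi_j+d+\gamma H$, that is,
$L_j\le C+d+\eps B\le(1-2\eps)B$. If $\pi_j>d$, then
$G(\pi)_j\ge\pi_j-d>0$. Hence $f\ge\pi_j-d$, that is,
$L_j\ge C-d\ge(1-5\eps)B$.
\end{proof}

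\begin{claim}\label{cl:integral}
Consider the integral run on $N$ from levels $b\ge0$ with
$\|b-\pi\|_\infty\le\delta$. The load of any block $Q$ differs from
$L(Q)$ by at most $\eps B/(8m)$ in each coordinate. Moreover, this run
sells at most $B$ copies of each item, it sells at least $(1-6\eps)B$
copies of each item with $\pi_j>d$, and its levels stay within $2B$ of
$\pi$ in each coordinate.
\end{claim}

\begin{proof}
By Claim~\ref{cl:stable}(b) and \eqref{eq:params}, the levels of this
run and of the guide are at distance at most $2\delta\sqrt m$ between
any two turns. The load of a block is the difference between the levels
at its two ends. So the two loads differ by at most
$4\delta\sqrt m=\eps B/(8m)$. The remaining statements follow from
Claim~\ref{cl:base}(b) with $Q=N$, and from $\delta\le B$.
\end{proof}

\begin{claim}\label{cl:safe}
The offset in line~\ref{ln:safe} exists, and it satisfies
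$0\le u'\le\theta_i\le u'+4md/\delta<1$.
\end{claim}

\begin{proof}
Claim~\ref{cl:base}(b), applied to $(N',\Lambda')$, gives $u'\le1/2$.
Within an interval of length $1$, each item rules out an open set of
offsets of measure at most $4d/\delta$. The items together rule out
measure at most $4md/\delta<\rho<1/2$. Hence the least permitted offset
from $u'$ onwards is within $4md/\delta$ of $u'$.
\end{proof}

\head{Correctness and truthfulness.} The offer to a bidder never uses
his own report, so Theorem~\ref{th:truthful} gives truthfulness. If
fewer than $k$ bidders have $h_i>0$, then all offers are zero. Only
these bidders take anything, and the allocation is feasible and optimal.

From now on, suppose that at least $k$ bidders have $h_i>0$. Call the
$k$ highest ranked bidders the \emph{leaders}. Let $\Lambda$ be the
smallest $h$-value of a leader, and let $N$ be the set of all remaining
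bidders. The symbols $\beta$, $\pi$ and $L$ now refer to the market
$(N,\Lambda)$. All leaders can receive their favorite bundles at once,
and $k\ge\eps B/2$, so
\begin{equation}\label{eq:scale}
\eps\Lambda B\le2k\Lambda\le2\,\OPT .
\end{equation}
Define the \emph{position} of $i\in N$ by
$u_i=\|L(N_{<i})\|_1/(2mB)$, where $N_{<i}=\{i'\in N:i'<i\}$. Positions
lie in $[0,1/2]$ and are nondecreasing in $i$.

\begin{lemma}\label{lem:agree}
Every $i\in N$ satisfies $|\theta_i-u_i|\le\rho$. His offer and his
bundle are exactly the prices he faces and the bundle he demands in the
integral run on $N$ from $[\pi]_{\theta_i}$.
\end{lemma}

\begin{proof}
Since $i$ is not a leader, line~\ref{ln:market} produces
$\Lambda'=\Lambda$ and $N'=N\setminus\{i\}$. Thus $N'_{<i}=N_{<i}$, and
$\|\pi'-\pi\|\le d$ by Claim~\ref{cl:base}(a). The number
$\pi'_j/\delta+\theta_i$ is at least $2d/\delta$ away from every
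integer, and it differs from $\pi_j/\delta+\theta_i$ by at most
$d/\delta$. Hence $[\pi']_{\theta_i}=[\pi]_{\theta_i}$, which proves the
second statement.

By Claim~\ref{cl:stable}(a), the fractional runs on $N_{<i}$ from $\pi$
and from $\pi'$ end at distance at most $d+1$. Their total loads are
therefore at distance at most $2d+1\le3d$. It follows that
$|u'-u_i|\le3d\sqrt m/(2mB)\le d/\delta$. Claim~\ref{cl:safe} now gives
$|\theta_i-u_i|\le(4m+1)d/\delta\le\rho$.
\end{proof}

\begin{lemma}\label{lem:splice}
The vector $Y=\sum_{i\in N}X_i$ satisfies $\|Y-L\|_\infty\le\eps B$. In
particular, the allocation is feasible, and $Y_j\ge(1-6\eps)B$ whenever
$\pi_j>d$.
\end{lemma}

\begin{proof}
As $\theta$ increases through $[0,1)$, each coordinate of $[\pi]_\theta$
changes at most once. So $[0,1)$ splits into at most $m+1\le2m$
intervals on which $[\pi]_\theta$ is constant. Fix one such interval
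$I$, and let $Y^I(Q)$ be the load of $Q\subseteq N$ in the corresponding
integral run. Define
\begin{gather*}
A_I=\{i\in N:\theta_i\in I\},\qquad Q_I=\{i\in N:u_i\in I\},\\
Z_I=\{i\in N:u_i\text{ is within }\rho\text{ of an endpoint of }I\}.
\end{gather*}
Lemma~\ref{lem:agree} shows that
\[
Y=\sum_IY^I(A_I)\qquad\text{and}\qquad
Q_I\setminus Z_I\subseteq A_I\subseteq Q_I\cup Z_I .
\]
Since positions are nondecreasing, both $Q_I\setminus Z_I$ and
$Q_I\cup Z_I$ are blocks, possibly empty. Loads are nonnegative, so
applying Claim~\ref{cl:integral} to these two blocks gives
\[
\big|Y^I(A_I)_j-L(Q_I)_j\big|\le\frac{\eps B}{8m}+L(Z_I)_j .
\]
Consider the bidders whose positions lie in a given interval of length
$2\rho$. By the definition of positions, all but the last of them have
total load at most $2\rho\cdot2mB$ in the guide, in $\ell_1$-norm. The
last adds at most $1$ to item $j$. Hence $L(Z_I)_j\le8\rho mB+2$. The
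sets $Q_I$ partition $N$, so summing over $I$ yields
\[
|Y_j-L_j|\le\frac{\eps B}{4}+16\rho m^2B+4m
=\frac{\eps B}{4}+\frac{7680\,m^6}{\eps^4}+4m\le\eps B ,
\]
where the last step uses \eqref{eq:supply}.

By Claim~\ref{cl:base}(b), we have $Y_j\le(1-\eps)B$ for every item, and
$Y_j\ge(1-6\eps)B$ if $\pi_j>d$. Whatever their offers are, the leaders
take at most $k\le\eps B$ further copies of each item.
\end{proof}

\head{Approximation.} We first bound the base prices, in a form that
also covers the markets used for the leaders.

\begin{claim}\label{cl:prices}
Let $(N',\Lambda')$ be a market formed from some of the bidders, with
$\Lambda'\le\Lambda$. Its base prices
$p'=(\Lambda'/H)\,\pi(N',\Lambda')$ satisfy $B\|p'\|_1\le2\,\OPT$.
\end{claim}

\begin{proof}
Consider the integral run from the base vector itself. By
Claim~\ref{cl:integral}, it gives a feasible allocation. Each bidder's
value is at least the price of his bundle, and prices never fall below
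$p'$. The items whose base level is at most $d$ contribute at most
$md\Lambda'/H$ to $\|p'\|_1$, and each other item sells at least
$(1-6\eps)B$ copies. Thus
\[
\OPT\ge(1-6\eps)B\big(\|p'\|_1-md\Lambda'/H\big).
\]
Also, $Bmd\Lambda'/H=\eps^2d\Lambda'\le2\eps^2\OPT$, by
\eqref{eq:params} and \eqref{eq:scale}. The claim follows because
$1/(1-6\eps)+2\eps^2\le2$.
\end{proof}

\begin{lemma}\label{lem:approx}
The welfare of the allocation is at least $(1-25\eps)\OPT$.
\end{lemma}

\begin{proof}
Let $(O_i)$ be an optimal allocation. Every bidder receives his demand,
so
\begin{equation}\label{eq:dual}
v_i(X_i)\ge v_i(O_i)+\ip{q_i}{X_i}-\ip{q_i}{O_i}.
\end{equation}
Let $p=\beta\pi$. For $i\in N$, Lemma~\ref{lem:agree} and
Claim~\ref{cl:integral} give
$\|q_i-p\|_\infty\le2\beta B=2\eps^2\Lambda/m$. Each of the two
allocations uses at most $mB$ copies in total, and therefore
\[
\sum_{i\in N}\ip{q_i}{X_i}\ge\ip pY-2\eps^2\Lambda B,\qquad
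\sum_{i\in N}\ip{q_i}{O_i}\le B\|p\|_1+2\eps^2\Lambda B .
\]
By Lemma~\ref{lem:splice},
\[
\ip pY\ge(1-6\eps)B\big(\|p\|_1-m\beta d\big)
\ge(1-6\eps)B\|p\|_1-\eps^2\Lambda B .
\]
Summing \eqref{eq:dual} over $N$, and using Claim~\ref{cl:prices} and
\eqref{eq:scale}, we obtain
\[
\sum_{i\in N}v_i(X_i)
\ge\sum_{i\in N}v_i(O_i)-6\eps B\|p\|_1-5\eps^2\Lambda B
\ge\sum_{i\in N}v_i(O_i)-22\eps\,\OPT .
\]

Now let $i$ be a leader. His offer is either zero, or it comes from an
integral run in a market $(N',\Lambda')$ with $\Lambda'\le\Lambda$. In
the latter case, Claims~\ref{cl:integral} and~\ref{cl:prices} for that
market, together with \eqref{eq:scale}, give
\[
\|q_i\|_1\le\|p'\|_1+2\eps^2\Lambda'\le3\,\OPT/B .
\]
By \eqref{eq:dual}, $v_i(X_i)\ge v_i(O_i)-3\,\OPT/B$. There are at most
$\eps B$ leaders, so together they lose at most $3\eps\,\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
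Theorem~\ref{th:truthful} gives truthfulness, Lemma~\ref{lem:splice}
gives feasibility, and Lemma~\ref{lem:approx} gives the welfare bound.
It remains to bound the running time. If $n\le B$, we bypass the
algorithm and offer zero prices to everyone, which is optimal. Otherwise
$J$ and $T$ are polynomial in $n$, $m$ and $1/\eps$, and each of the $n$
offers takes $O(nJT)$ queries. All levels are rationals of polynomial
length, since only $T$ multiplications by $1-\gamma$ occur in one offer.
The offset $\theta_i$ is found by sorting the endpoints of $O(m)$
forbidden intervals.
\end{proof}

\section{Routing with Private Terminals}

Let a directed or undirected graph have $m$ edges, each of capacity $B$.
Every agent wants at most one connection of unit demand. His private
type consists of a list of alternatives $(s,t,w)$, each with two
terminals and a value, together with a nonnegative cost for using each
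edge. Serving an alternative along a path is worth $w$ minus the agent's
cost of the path. The aim is to maximize the total worth subject to the
capacities.

\begin{theorem}\label{th:routing}
For every $\eps\in(0,1]$ and $B\ge Km^6/\eps^5$, this problem has a
deterministic truthful polynomial-time $(1+\eps)$-approximation
mechanism.
\end{theorem}

\begin{proof}
Take the edges as the items. Let $v_i(S)$ be the largest worth that
agent $i$ can obtain from a path inside $S$, or $0$ if no path has
positive worth. This auction has the same optimum as the routing
problem. To answer a demand query, compute a shortest path for each
alternative, where the length of an edge is its price plus the agent's
cost. Return the most profitable of these paths if its utility is
positive, and the empty set otherwise. Value queries are answered
similarly. Corollary~\ref{cor:main} applies, and every nonempty
allocated bundle is a path.
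\end{proof}

\section{Auctions with Logarithmic Supply}

A randomized mechanism is \emph{universally truthful} if it is truthful
for every outcome of its coins. A random order removes the need for a
base vector, and lets us return to the exponential prices
of~\cite{AGG}. The analysis follows the approach of~\cite{AD,GM}, and
the leaders take the place of assumptions on the magnitudes of values.

\subsection{The algorithm}

Draw independent uniform times $t_i\in[0,1]$ for the bidders. Let
\[
w(t)=B\Big(1+\frac{\eps}{\sqrt{1-t}}\Big),\qquad
c(t)=(1-6\eps)\int_0^tw(s)\,ds ,
\]
and note that $c(1)=(1-6\eps)(1+2\eps)B\le(1-4\eps)B$. In the
\emph{timed run} on a market $(N,\Lambda)$, each bidder of $N$ takes his
demand at his time. The price of item $j$ at time $t$ is
\[
y_j(t)=\frac{\eps\Lambda}{m}\,e^{\eps(\ell_j(t)-c(t))},
\]
where $\ell_j(t)$ is the number of copies taken before time $t$.
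Mechanism \textsf{Timed-Prices}$(\eps)$ computes the offer to bidder $i$
by executing lines~\ref{ln:zero} and~\ref{ln:market} of
\textsf{Spliced-Prices}, and returning the prices $y(t_i)$ of the timed
run on $(N',\Lambda')$.

\begin{theorem}\label{th:random}
For $\eps\le1/25$ and $B\ge12\eps^{-2}\ln(m/\eps)$,
\textsf{Timed-Prices}$(\eps)$ is universally truthful, always feasible,
and has expected welfare at least $(1-25\eps)\OPT$.
\end{theorem}

\begin{proof}
For fixed times, the mechanism is a pricing rule, so it is universally
truthful. As before, we may assume that there are $k$ leaders, and we
define $(N,\Lambda)$ from them. Inequality \eqref{eq:scale} still holds,
and so $\Lambda\le\eps^2\Lambda B\le2\eps\,\OPT$. The bidders of $N$
receive exactly their bundles in the timed run on $(N,\Lambda)$.

In that run, item $j$ is demanded only when $y_j<\Lambda$. Hence
$y_j\le2\Lambda$ at all times, and the number of copies taken is at most
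$c(1)+\ln(m/\eps)/\eps+1\le(1-\eps)B$. This leaves room for the leaders.

Let $\Phi(t)=\sum_jy_j(t)$, and let $R\le\OPT$ be the total payment in
the run. We have $\Phi(0)=\eps\Lambda$. Between arrivals,
$\Phi'=-\eps(1-6\eps)w\Phi$. A payment of $z$ raises $\Phi$ by
$(e^\eps-1)z\le\eps(1+\eps)z$. Since $\Phi\ge0$, we get
\begin{equation}\label{eq:potential}
\int_0^1w\Phi\,dt\le\frac{\Lambda+(1+\eps)R}{1-6\eps}
\le(1+10\eps)R+2\Lambda .
\end{equation}

Let $(O_i)$ be optimal, let $\tau=1-\eps^2$, and let $W_j(t)$ count the
bidders $i\in N$ with $j\in O_i$ and $t_i\ge t$. On the event
$t_i\ge t$, the prices $y(t)$ equal those of the run without $i$, which
is independent of $t_i$. Therefore
\[
\E\sum_{i\in N:\,t_i\le\tau}\ip{y(t_i)}{O_i}
=\int_0^\tau\E\sum_jy_j(t)\frac{W_j(t)}{1-t}\,dt .
\]
The variable $W_j(t)$ is binomial with mean at most $(1-t)B$. For
$t\le\tau$ we have $\eps/\sqrt{1-t}\le1$, and the Chernoff bound gives
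\[
\Pr\big[W_j(t)>(1-t)w(t)\big]\le e^{-\eps^2B/3}\le\eps^4/m .
\]
Also, $y_j(t)W_j(t)/(1-t)\le2\Lambda B/\eps^2$ always holds for
$t\le\tau$. So the integral above is at most
$\E\int_0^1w\Phi\,dt+2\eps^2\Lambda B$.

Each bidder's utility is nonnegative, and at least his utility for
$O_i$. Welfare is the sum of payments and utilities. By
\eqref{eq:potential}, the expected welfare of $N$ is thus at least
\[
(1-\eps^2)\sum_{i\in N}v_i(O_i)-10\eps\,\E R-2\Lambda-2\eps^2\Lambda B
\ge\sum_{i\in N}v_i(O_i)-19\eps\,\OPT .
\]
Finally, the time of a leader $i$ is independent of the run that
determines his offer. Applying \eqref{eq:potential} to that run, and
using $w\ge B$, gives $\E\|q_i\|_1\le2\,\OPT/B$. By \eqref{eq:dual}, the
leaders lose at most $2\eps\,\OPT$ in expectation.
\end{proof}

\end{document}
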